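\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks]{hyperref}
\usepackage[width=5.64in,height=7.96in,centering]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\FF}{\mathbb{F}}
\renewcommand{\k}{\Bbbk}
\newcommand{\A}{\mathcal{A}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\pH}{{}^{p}\mathcal{H}}
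\newcommand{\hG}{\widehat{G}}
\newcommand{\hX}{\widehat{X}}
\newcommand{\set}[1]{\{#1\}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Char}{Char}
\DeclareMathOperator{\MS}{SS}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\rank}{rank}

\title{Novikov homology and linearity of jump loci}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that, in every degree, the homological Bieri--Neumann--Strebel--Renz
invariant of a normal complex algebraic variety or a compact K\"ahler manifold
is the complement of a finite arrangement of rational linear subspaces.
We also show that the cohomology jump loci of such a space are finite unions
of translated subtori, over a field of any characteristic. The first result
extends the linearity found by Delzant and Rogov in degree one. The second
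carries the structure theorem of Green--Lazarsfeld, Simpson, Arapura and
Budur--Wang over to positive characteristic. Both come from an exactness
property of the cohomology of half-spaces with perverse coefficients.
We give applications to linear and elliptic arrangements.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Overview}
The characteristic varieties of a smooth complex algebraic variety are much
simpler than those of a general finite complex: they are finite unions of
translated subtori. The proofs of this fact use Hodge theory, $D$-modules or
arithmetic, and they concern finite-dimensional local systems in
characteristic zero. Does linearity have a topological cause, which would
make it persist for other coefficients?

For the companion phenomenon of generic vanishing, Denham, Suciu and Yuzvinsky
\cite{DSY16} showed that, on complements of linear and elliptic arrangements,
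the coefficients need not be finite-dimensional or defined over a field. They
named Novikov homology and the $\Sigma$-invariants as a further application.
Here we describe the locus where such vanishing fails. We prove that it is
linear, both for Novikov coefficients over the full fundamental group and for
rank~$1$ local systems in any characteristic. The results hold in every degree,
for all normal varieties and all compact K\"ahler manifolds.

\subsection{The $\Sigma$-invariants}
Let $X$ be a connected space with the homotopy type of a finite CW-complex,
and let $\pi=\pi_1(X)$. A class $\xi\in H^1(X,\R)$ determines a completion
$\widehat{\Z\pi}_\xi$ of the group ring, and one sets
\begin{equation}
\label{eq:sigma}
\Sigma^q(X,\Z)=\set{\xi\neq0 : H_i(X,\widehat{\Z\pi}_\xi)=0
\text{ for all $i\le q$}}.
\end{equation}
These sets go back to Bieri, Neumann, Strebel and Renz \cite{BNS87,BR88};
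see \cite{FGS10,PS10} for this formulation. They control the finiteness
properties of abelian covers. When $X$ is aspherical, they decide which
subgroups of $\pi$ containing the commutator subgroup are of type
$\mathrm{FP}_q$. In general they need not be symmetric or rationally defined.

For a compact K\"ahler manifold, Delzant \cite{De10} proved that the complement
of $\Sigma^1$ consists of the classes pulled back from hyperbolic orbifold
curves, and Rogov \cite{Ro24} did the same for smooth quasi-projective
varieties. In higher degrees, there are upper bounds in terms of characteristic
varieties \cite{PS10,Su21}, and there are sufficient conditions for membership
which come from $1$-forms with small zero sets \cite{Si93a,KP15,LP24}.
We know of no earlier structure theorem for $q\ge2$.

Our first main result (Theorem~\ref{thm:sigma}) is the following. If $X$ is a
normal variety or a compact K\"ahler manifold, then for each $q$ there are
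finitely many morphisms $f_k\colon X\to G_k$, to semi-abelian varieties or to
compact complex tori respectively, such that
\begin{equation}
\label{eq:main}
\Sigma^q(X,\Z)=H^1(X,\R)\setminus\bigcup_k f_k^*H^1(G_k,\R).
\end{equation}
In particular, $\Sigma^q(X,\Z)$ is symmetric, and it is either empty or dense.
If $X$ is smooth, each fiber product $X\times_{G_k}X$ has codimension at most
$q$ in $X\times X$; for $q=1$, this says that $f_k$ is constant or a pencil.

The theorem concerns the homological invariants of the space $X$. They agree
with those of $\pi$ when the universal cover is $q$-connected. We make no claim
about the homotopical invariants, nor about $\Sigma^2$ of an arbitrary K\"ahler
group.

\subsection{Characteristic varieties}
For an algebraically closed field $k$, let
\begin{equation}
\label{eq:cv}
\V^i_r(X,k)=\set{\chi\in\Hom(\pi,k^*) : \dim H^i(X,k_\chi)\ge r}.
\end{equation}
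If $k=\C$ and $X$ is smooth and quasi-projective, these are finite unions of
torsion translates of subtori \cite{GL91,Si93b,Ar97,BW15}. Linearity also holds
for constructible complexes with complex coefficients on abelian and
semi-abelian varieties \cite{Sch15,LMW21}. In positive characteristic, Delzant
\cite{De08} treated degree one for K\"ahler manifolds. Bhatt, Schnell and
Scholze \cite{BSS18} proved generic vanishing over any field, but their proofs
of linearity and of the sharp codimension estimate use characteristic zero.
On an algebraic torus the methods of Gabber and Loeser \cite{GL96} are
available, so the difficulty lies in the compact directions.

Our second main result (Theorems~\ref{thm:linear} and \ref{thm:cv}) is that
linearity holds over every $k$, for the same spaces $X$ as above, and for all
constructible complexes on semi-abelian varieties and compact tori.
In characteristic $p$, the components of \eqref{eq:cv} are torsion translates.
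It follows that the mod~$p$ Betti numbers of the congruence abelian covers of
$X$, of level prime to $p$, are given by a quasi-polynomial.

\subsection{Half-spaces and perverse sheaves}
We push the chains of the universal cover of $X$ forward to the universal cover
of its Albanese variety $G$. This gives a complex of sheaves whose stalks are
very large, but which is locally constant along a periodic complex
stratification. Novikov homology is the inverse limit of its compactly supported
cohomology groups on the half-spaces $\set{\xi\le b}$. We show that this
cohomology is an exact functor of perverse sheaves, and that its kernel does not
depend on $\xi$, as long as $\xi$ avoids finitely many subspaces of the form
$H^1(G/G',\R)$. On each of those subspaces we start again, with $G/G'$ in place
of $G$.

Several ingredients have been used before. The Morse theory of the real part
of a holomorphic $1$-form appears in \cite{Si93a,De10,LMW19,LP24,KoS24}.
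The Gauss map of a conormal variety was applied to perverse sheaves by Franecki
and Kapranov \cite{FK00}; see also \cite{DHL24}. Negligible perverse sheaves are
central to \cite{GL96,KW15}. The use of valuations to study jump loci follows
\cite{De08}. What we add is the exactness statement for arbitrary stalks and
arbitrary real classes. It rules out cancellation between critical points, and
so turns a sufficient condition for vanishing into a necessary one.

\subsection{Arrangements}
Let $U$ be the $n$-dimensional complement of an essential projective hyperplane
arrangement, or of an elliptic arrangement. Then the subspaces in
\eqref{eq:main} have codimension at least $n-q$. In the linear case, for $q<n$,
each of them lies in the resonance hyperplane of a connected flat. The results
apply, in particular, to all the homological $\Sigma$-invariants of the pure
braid groups and the pure elliptic braid groups.

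\section{Half-spaces and perverse sheaves}
\label{sect:half}

\subsection{Conventions}
\label{subsec:conv}
Throughout, $\k$ is a principal ideal domain. We work in one of two settings.
In the \emph{algebraic} setting, varieties, morphisms and stratifications are
complex algebraic, and $G$ is a semi-abelian variety, that is, an extension of
an abelian variety by $(\C^*)^\ell$. In the \emph{compact} setting, a variety
is a compact reduced complex space, morphisms and stratifications are complex
analytic, and $G$ is a compact complex torus, so $\ell=0$. We write
$\overline G$ for the compactification of $G$ as a $(\PP^1)^\ell$-bundle.

Write $G=V/\Lambda$, where $V=\Lie G$ and $\Lambda=\pi_1(G)$, and fix an
invariant metric. A \emph{subgroup} of $G$ will always be a connected, closed
algebraic (respectively, analytic) subgroup. A subgroup $G'$ is determined by
$\pi_1(G')=\Lambda\cap\Lie G'$, so there are only countably many. We identify
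$H^1(G/G',\R)$ with the annihilator of $\pi_1(G')$ in
$H^1(G,\R)=\Hom(\Lambda,\R)$.

We write $T^*G=G\times V^*$, and identify a complex covector with its real
part. The quotient $G_c=G/(\R_{>0})^\ell$ is the compact real torus
$\Lambda_\R/\Lambda$. A class $\xi\in H^1(G,\R)$ therefore defines a real linear
function $h_\xi\colon V\to\Lambda_\R\to\R$. Let $\alpha_\xi\in V^*$ be its
differential. If $\alpha_\xi$ vanishes on $\Lie G'$, then
$\xi\in H^1(G/G',\R)$.

Let $\cS$ be a finite Whitney stratification of $G$. Its conormal variety
\[
N=\bigcup_{S\in\cS}T^*_SG\subseteq G\times V^*
\]
is closed; let $N_x$ be the fiber over $x$. We use the same notation on any
connected covering space $\hG$ of $G$. A bounded complex of sheaves of
$\k$-modules is \emph{weakly constructible} if its cohomology sheaves are
locally constant on the strata. It is \emph{constructible} if their stalks are
also finitely generated. For a smooth real function $\psi$, put
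\[
\mu_x(\psi,\K)=\big(R\Gamma_{\set{\psi\ge\psi(x)}}\K\big)_x .
\]
We use the following facts, none of which requires finitely generated stalks.
See \cite[\S\S8.4, 8.6, 10.3]{KS90} and \cite[Ch.~4--6]{Sc03}.

\begin{enumerate}
\item[(S1)] The microsupport $\MS(\K)$ of a weakly constructible complex is
contained in $N$. (For complex strata, Whitney's conditions are equivalent to
the $\mu$-condition of \cite{KS90}.)
\item[(S2)] Weakly constructible complexes carry the middle perverse
$t$-structure. We have $\pH^j(\K)=0$ for all $j>m$ if and only if, on each
stratum $S$, the cohomology sheaves of $\K$ vanish in degrees above
$m-\dim_\C S$. We call the objects of the heart \emph{perverse sheaves}.
\item[(S3)] Suppose that, near $x$, the function $\psi$ is the real part of a
holomorphic submersion, and $d\psi(y)\notin N_y$ for $y\ne x$. Then
$\mu_x(\psi,\K)$ is the stalk of a complex of vanishing cycles supported at $x$.
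It is concentrated in degree $0$ when $\K$ is perverse, so $\mu_x(\psi,-)$ is
exact on perverse sheaves. It has finitely generated cohomology when $\K$ is
constructible.
\end{enumerate}

\subsection{The Gauss map}
Assume $G\neq0$, and let $\gamma\colon N\to V^*$ be the projection. For
algebraic tori, the residue computation in the next proof is familiar from the
study of critical points of master functions; compare \cite{SV23}.

\begin{lemma}
\label{lem:gauss}
There are finitely many nonzero subgroups $G_1,\dots,G_m$ of $G$ such that
$\gamma$ is proper, with finite fibers, over
$\Omega=V^*\setminus\bigcup_j(\Lie G_j)^\perp$.
\end{lemma}

\begin{proof}
Let $\overline N$ be the closure of $N$ in $\overline G\times V^*$. It is proper
over $V^*$. Let $B$ be the set of those $\alpha\in V^*$ whose fiber in
$\overline N$ has positive dimension or meets $\overline N\setminus N$. Then $B$
is a closed analytic cone, hence algebraic, and $\gamma$ is proper with finite
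fibers over its complement. We claim that each $\alpha\in B$ vanishes on the Lie
algebra of a nonzero subgroup. This will suffice, because an irreducible
component of $B$ which is covered by countably many linear subspaces lies in one
of them.

Suppose first that the fiber of $\alpha$ meets $\overline N\setminus N$. Choose
a holomorphic arc $(x(s),\alpha(s))$ in $\overline N$, with $\alpha(0)=\alpha$
and $x(0)\notin G$, which lies in a single $T^*_SG$ for $s\ne0$. A local
trivialization of $G$ as a $(\C^*)^\ell$-bundle shows that $x(s)=v(s)\,x_0(s)$,
where $v\colon\C^*\to(\C^*)^\ell$ is a nontrivial cocharacter and $x_0$ is a
holomorphic arc in $G$. Hence $x'(s)=v'(1)/s+O(1)$ in $V$. Since $\alpha(s)$
annihilates $x'(s)$, we get $\alpha(v'(1))=0$. So the image of $v$ is the
required subgroup.

Otherwise, $\gamma^{-1}(\alpha)$ contains an irreducible subvariety
$Z\subseteq G$ of positive dimension. A dense open subset of $Z$ lies in one
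stratum, so the invariant $1$-form $\alpha$ restricts to zero on the smooth part
of $Z$. For large $r$, the map
\[
Z^{2r}\to G,\qquad (z_1,z_1',\dots,z_r,z_r')\mapsto\prod_i z_i(z_i')^{-1}
\]
has a nonzero subgroup $G'$ as its image. The pullback of $\alpha$ under this
map is zero. By generic smoothness, $\alpha$ vanishes on $\Lie G'$.
\end{proof}

We fix such a list for $\cS$, and we include $G$ in it, so that
$0\notin\Omega$. As the complement of finitely many proper complex subspaces,
$\Omega$ is connected.

\begin{definition}
\label{def:generic}
A class $\xi\in H^1(G,\R)$ is \emph{generic} if it lies in none of the proper
subspaces $H^1(G/G_j,\R)$. In that case $\alpha_\xi\in\Omega$.
\end{definition}

Call $x$ a \emph{critical point} of $\alpha\in\Omega$ if $\alpha\in N_x$. There
are finitely many of them in $G$. Since $\gamma$ is proper over $\Omega$, every
open neighborhood $O\subseteq G$ of the critical set satisfies
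\begin{equation}
\label{eq:uniform}
\inf_{x\notin O}\dist(\alpha,N_x)>0.
\end{equation}

\subsection{Morse groups}
Let $\hG\to G$ be a connected covering, and let $P$ be a perverse sheaf on
$\hG$. For a critical point $x\in\hG$ of $\alpha\in\Omega$, write
$\mu_x(\alpha,P)$ for the module $\mu_x(\psi,P)$, where $\psi$ is a local
primitive of $\alpha$.

\begin{lemma}
\label{lem:morse}
Let $h$ and $\psi$ be smooth functions on an open set $U\subseteq\hG$, and let
$b,c\in\R$. Assume that $D=\set{h\le b,\ \psi\ge c}$ is compact, and that:
\begin{enumerate}
\item if $h(x)=b$, then the segment from $dh(x)$ to $d\psi(x)$ misses $N_x$;
\item the set $Z=\set{x\in D: d\psi(x)\in N_x}$ is finite, and near each of its
points $d\psi$ is a constant covector belonging to $\Omega$.
\end{enumerate}
Then, for $c<c'\le\infty$, the cohomology
$H^*_c(\set{h\le b,\ c<\psi\le c'},P)$ is concentrated in degree $0$. It has a
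finite filtration whose graded pieces are the modules $\mu_x(\psi,P)$, for
$x\in Z$ with $c<\psi(x)\le c'$.
\end{lemma}

\begin{proof}
Let $P_D$ be the restriction of $P$ to $D$, extended by zero. Take a point
$x\in D$ with $\psi(x)>c$. If $h(x)<b$, then $P_D=P$ near $x$. If $h(x)=b$, then
$dh(x)\notin N_x$, and \cite[Props.~5.3.3, 5.4.14]{KS90} give
\[
\MS(P_D)_x\subseteq N_x-\R_{\ge0}\,dh(x).
\]
By the first hypothesis, this set does not contain $d\psi(x)$. So on
$\set{\psi>c}$, the graph of $d\psi$ meets $\MS(P_D)$ only over $Z$.

Now apply the microlocal Morse lemma to the compactly supported complex $P_D$;
see \cite[Cor.~5.4.19 and the proof of Prop.~5.4.20]{KS90}. For
$c\le c_1<c_2$, the restriction
\[
R\Gamma(\set{\psi\le c_2},P_D)\to R\Gamma(\set{\psi\le c_1},P_D)
\]
is an isomorphism if $(c_1,c_2]$ misses $\psi(Z)$. If $(c_1,c_2]$ meets
$\psi(Z)$ only in $c_2$, its fiber is the sum of the $\mu_x(\psi,P)$ over the
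points $x\in Z$ at that level. These lie in degree $0$, by (S3). The complex to
be computed is the fiber for $c_1=c$ and $c_2=c'$.
\end{proof}

\begin{lemma}
\label{lem:negligible}
The condition that $\mu_x(\alpha,P)=0$ for all critical points $x\in\hG$ of
$\alpha$ does not depend on $\alpha\in\Omega$.
\end{lemma}

\begin{proof}
Let $x$ be a critical point of $\alpha$. Choose concentric closed balls
$B'\subsetneq B$ about $x$ containing no other critical point, and let $h$ be
the primitive of $\alpha$ on $B$ with $h(x)=0$. Choose a smooth function
$\rho\ge0$ which is zero on $B'$ and positive on $\partial B$, with
$|d\rho(y)|<\dist(\alpha,N_y)$ for $y\notin B'$. Put $\psi=h-\rho$, and take
$b>0$ with $2b<\min_{\partial B}\rho$. Then Lemma~\ref{lem:morse} applies in the
interior of $B$, with $c=-b$, and gives
\[
H^0_c(\set{h\le b,\ \psi>-b},P)=\mu_x(\alpha,P).
\]

Let $\beta$ be a cutoff function which equals $1$ near $x$ and has support in
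the interior of $B'\cap\set{|h|\le b/2}$. For $\alpha'$ near $\alpha$, with
primitive $h'$ vanishing at $x$, put $\psi'=\psi+\beta\,(h'-h)$. If $\alpha'$ is
close enough to $\alpha$, replacing $\psi$ by $\psi'$ does not change the region
above. Moreover, the points $y$ with $d\psi'(y)\in N_y$ are then the critical
points of $\alpha'$ in $B$, and $\beta=1$ near them. By Lemma~\ref{lem:morse}
again, $\mu_x(\alpha,P)$ is filtered by the modules $\mu_y(\alpha',P)$ at those
points.

All these choices can be made on $G$, where $\alpha$ has finitely many critical
points. By \eqref{eq:uniform}, a nearby $\alpha'$ has no critical points outside
the chosen balls. Thus the condition is locally constant on the connected set
$\Omega$.
\end{proof}

We call $P$ \emph{negligible} if it satisfies the condition of
Lemma~\ref{lem:negligible}.

\subsection{Cohomology of half-spaces}
Let $\xi$ be a generic class which vanishes on $\pi_1(\hG)$, so that $h=h_\xi$
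is defined on $\hG$. A real number is \emph{regular} if it is not the value of
$h$ at a critical point of $\alpha_\xi$. The critical values may be dense, but
there are only countably many. For regular $b$ and weakly constructible $\K$,
put
\begin{equation}
\label{eq:Mb}
M^j_b(\K)=H^j_c(\set{h\le b},\K).
\end{equation}

\begin{theorem}
\label{thm:half}
With notation as above:
\begin{enumerate}
\item the functor $M^0_b$ is exact on perverse sheaves, and
$M^j_b(\K)=M^0_b(\pH^j\K)$;
\item for regular values $a<b$, the restriction $M^j_b(\K)\to M^j_a(\K)$ is
onto;
\item $M^j_b(\K)=0$ for all regular $b$ if and only if $\pH^j\K$ is negligible.
\end{enumerate}
\end{theorem}

\begin{proof}
Choose $r>0$ so that the balls of radius $2r$ about the critical points in $G$
are embedded and disjoint. By \eqref{eq:uniform}, there is an $\epsilon>0$ with
$\dist(\alpha_\xi,N_x)\ge\epsilon$ outside the balls of radius $r$. The same
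holds on $\hG$.

Let $\theta\colon\hG\to\hG$ be a smooth map with bounded derivative which
preserves each larger ball, is the identity outside them, and collapses each
smaller ball to its center. As a real Lie group, $\hG$ is the product of a
compact torus and a vector space. So it carries a proper smooth function
$\rho_0\ge0$ with bounded derivative. A small positive multiple $\rho$ of
$\rho_0\circ\theta$ is proper, is constant on each smaller ball, and satisfies
$|d\rho|<\epsilon$.

For $0\le\delta\le1$, the covector $dh-\delta\,d\rho$ lies in $N_x$ only when
$x$ is a critical point of $\alpha_\xi$. Hence Lemma~\ref{lem:morse} applies to
$\psi=h-\delta\rho$, for any $0<\delta\le1$, any regular $b$, and any $c$.

Let $P$ be perverse. As $c\to-\infty$, the open subsets
$D_c=\set{h\le b,\ h-\rho>c}$ exhaust the half-space $\set{h\le b}$. By
Lemma~\ref{lem:morse}, the cohomology $H^*_c(D_c,P)$ lies in degree $0$. So does
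$H^*_c(D_c\setminus D_{c'},P)$ for $c<c'$, and therefore the transition maps are
injective. It follows that $M^j_b(P)=0$ for $j\neq0$, and that $M^0_b(P)$ has an
exhaustive increasing filtration, starting at zero, whose graded pieces are the
modules $\mu_x(\alpha_\xi,P)$ with $h(x)<b$. This proves (1) and (3).

For (2), the slab $\set{a<h\le b}$ is the increasing union, as $\delta\to0$, of
its open subsets $\set{h\le b,\ h-\delta\rho>a}$. By Lemma~\ref{lem:morse},
we have $H^1_c(\set{a<h\le b},P)=0$. So $M^0_b(P)\to M^0_a(P)$ is onto, and we
apply (1).
\end{proof}

\section{Novikov homology}
\label{sect:novikov}

\subsection{Covers and completions}
Let $\Gamma$ be a group, and let $\xi\colon\Gamma\to\R$ be a homomorphism. The
\emph{Novikov ring} $\widehat{\k\Gamma}_\xi$ consists of the formal sums
$\sum n_gg$ such that, for each $b$, only finitely many $g$ have $n_g\ne0$ and
$\xi(g)\le b$. If $p\colon\hX\to X$ is a principal $\Gamma$-covering, each right
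$\k\Gamma$-module $M$ defines a local system $M\otimes_{\k\Gamma}p_!\k$ on $X$,
which we also denote by $M$. We turn characters into local systems by the same
rule.

Let $X$ be a variety with a fixed stratification, and let $f\colon X\to G$ be a
morphism.

\begin{definition}
A \emph{cover of $f$} consists of a principal $\Gamma$-covering
$p\colon\hX\to X$, a connected covering $\hG\to G$, and a lift
$\hat f\colon\hX\to\hG$ of $f$ which is equivariant for a homomorphism
$\Gamma\to\Lambda/\pi_1(\hG)$. A class $\xi\in H^1(G,\R)$ is \emph{compatible}
with the cover if it vanishes on $\pi_1(\hG)$.
\end{definition}

A compatible class defines a homomorphism $\xi\colon\Gamma\to\R$ and a function
$h_\xi$ on $\hG$. For a constructible complex $\F$ on $X$, we put
\[
\K=R\hat f_!\,p^*\F .
\]
The groups $M^j_b(\K)$ of \eqref{eq:Mb} make sense for all $b$, and they form an
inverse system as $b\to+\infty$.

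\begin{lemma}
\label{lem:milnor}
For each compatible class $\xi$, there is an exact sequence of
$\k\Gamma$-modules
\[
0\to{\varprojlim}^1 M^{j-1}_b(\K)\to
H^j_c(X,\F\otimes\widehat{\k\Gamma}_\xi)\to\varprojlim M^j_b(\K)\to0 .
\]
\end{lemma}

\begin{proof}
Choose a compactification $\overline X$ such that $f$ extends to
$\overline X\to\overline G$. In local trivializations, the map $G\to G_c$ is
given by $z\mapsto z/|z|$ on each factor $\C^*$. So the graph of the composite
$X\to G_c$ is a subanalytic subset of $\overline X\times G_c$. Triangulate its
closure so that each stratum of $X$ is a union of open simplices. There are
finitely many simplices, and the map to $G_c$ is continuous on each closed one.
The function $h=h_\xi\circ\hat f$ is locally pulled back from $G_c$. Hence its
oscillation on the lifted open simplices of $\hX$ is bounded by a constant $C_0$.

Represent $\F$ by a bounded complex of sheaves which are constant on the open
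simplices, with finitely generated stalks \cite[Thm.~8.1.11]{KS90}. Let $C$ be
the complex of finitely supported cellular cochains of $\hX$ with coefficients
in $p^*\F$. Then $\widehat{\k\Gamma}_\xi\otimes_{\k\Gamma}C$ computes
$H^*_c(X,\F\otimes\widehat{\k\Gamma}_\xi)$.

Let $\hX_b$ be the union of the open simplices on which $h\le b$. This set is
closed in $\hX$, and $H^*_c(\hX_b,p^*\F)$ is computed by a quotient $C_b$ of $C$.
By the definition of the Novikov ring,
$\widehat{\k\Gamma}_\xi\otimes_{\k\Gamma}C=\varprojlim C_b$. The transition maps
are onto, so we obtain the Milnor sequence for the tower $H^*(C_b)$. Finally,
\[
\set{h\le b-C_0}\subseteq\hX_b\subseteq\set{h\le b}.
\]
Thus this tower has the same $\varprojlim$ and $\varprojlim^1$ as the tower
$H^*_c(\set{h\le b},p^*\F)=M^*_b(\K)$.
\end{proof}

\subsection{Generic classes}
By the stratification theory of proper maps and Thom's first isotopy lemma,
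applied to a compactification of $f$, there is a Whitney stratification of $G$
such that $f$ is a locally trivial fibration of stratified spaces over each
stratum; see \cite[\S\S I.1.5, I.1.7]{GM88}. We fix one, and we call $\xi$
\emph{generic for $f$} if it is generic in the sense of
Definition~\ref{def:generic}. This notion depends neither on $\F$ nor on the
cover.

\begin{theorem}
\label{thm:generic}
The complex $\K$ is weakly constructible. If $\xi$ is compatible with the cover
and generic for $f$, then
\[
H^j_c(X,\F\otimes\widehat{\k\Gamma}_\xi)=\varprojlim M^0_b(\pH^j\K).
\]
This group vanishes if and only if $\pH^j\K$ is negligible. In particular, its
vanishing does not depend on the choice of such a class $\xi$.
\end{theorem}

\begin{proof}
Let $B$ be a small ball in a stratum of $\hG$, and identify it with its image in
$G$. Then $f^{-1}(B)=B\times F$, and $\hat f^{-1}(B)$ is a covering space of a
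union of components of $B\times F$. So $\hat f^{-1}(B)=B\times\widehat F$, and on
this product $p^*\F$ is pulled back from $\widehat F$. By base change for
$R\hat f_!$, the cohomology sheaves of $\K$ are constant on $B$. The complex is
bounded because $\hX$ has finite dimension.

By Theorem~\ref{thm:half}(2), the towers in Lemma~\ref{lem:milnor} have
surjective transition maps. So $\varprojlim^1$ vanishes, and $\varprojlim$
vanishes only if every term does. Now use parts (1) and (3) of that theorem.
\end{proof}

\subsection{A stratification of $H^1$}
For each subgroup $G'\ne G$, fix the choices above for the composite
$X\to G/G'$.

\begin{theorem}
\label{thm:strata}
There is a finite set $\G$ of subgroups of $G$, containing $0$ and depending
only on $f$ and the stratification of $X$, with the following properties. For
$\xi\ne0$, let
\[
\G_\xi=\set{G'\in\G:\xi\in H^1(G/G',\R)}.
\]
\begin{enumerate}
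\item If $G'$ is maximal in $\G_\xi$, then $\xi$ is generic for $X\to G/G'$.
\item For any $\k$, any constructible $\F$, any cover of $f$ and any $j$,
the vanishing of $H^j_c(X,\F\otimes\widehat{\k\Gamma}_\xi)$ for a nonzero
compatible class $\xi$ depends only on $\G_\xi$.
\end{enumerate}
\end{theorem}

\begin{proof}
Start with the subgroup $0$. Whenever $G'\ne G$ has been included in $\G$,
include also the preimages of the subgroups of $G/G'$ given by
Lemma~\ref{lem:gauss}. Dimensions increase at each step, so $\G$ is finite.
Property (1) holds by construction.

For (2), choose $G'$ maximal in $\G_\xi$. We get a cover of $X\to G/G'$ by
keeping $\Gamma$ and $\hX$, and replacing $\hG$ with the quotient of $V/\Lie G'$
by the image of $\pi_1(\hG)$. Every compatible class $\xi'\ne 0$ with
$\G_{\xi'}=\G_\xi$ is compatible with this new cover, and is generic by (1).
So Theorem~\ref{thm:generic} applies.
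\end{proof}

\section{The $\Sigma$-invariants}
\label{sect:sigma}

\subsection{Albanese maps}
In this section, $X$ is a connected normal algebraic variety or a connected
compact K\"ahler manifold, and $\pi=\pi_1(X)$. The following fact is standard.

\begin{lemma}
\label{lem:alb}
There is a morphism $a\colon X\to G$, to a semi-abelian variety or a compact
complex torus respectively, which induces an isomorphism on $H^1(-,\Q)$.
\end{lemma}

\begin{proof}
If $X$ is smooth, take the Albanese map; see \cite{Ii76} for the non-compact
case. Otherwise, let $Y\to X$ be a resolution. Its fibers are compact and
connected, so $H^1(X,\Q)$ is a mixed Hodge substructure of $H^1(Y,\Q)$. By
\cite[10.1.3]{De74}, it equals $H^1(G,\Q)$ for a quotient $G$ of the Albanese
variety of $Y$. The restriction of $Y\to G$ to a fiber of $Y\to X$ is zero on
$H^1$. Hence it lifts to $V$, and is constant. Since $X$ is normal, the morphism
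descends to $X$.
\end{proof}

We use $a$ to identify $H^1(X,\R)$ with $H^1(G,\R)$. The universal covers of $X$
and $G$ form a cover of $a$, with $\Gamma=\pi$, and every class is compatible
with it. The dualizing complex $\omega_X$ is constructible, and
\begin{equation}
\label{eq:dualizing}
H_i(X,M)=H^{-i}_c(X,\omega_X\otimes M)
\end{equation}
for every local system $M$.

\subsection{Linearity}
Define $\Sigma^q(X,\k)$ as in \eqref{eq:sigma}, with $\k$ in place of $\Z$.
Some authors use $-\xi$ in this definition; by the next theorem, the sign makes
no difference here.

\begin{theorem}
\label{thm:sigma}
Let $X$ be a connected normal complex algebraic variety or a connected compact
K\"ahler manifold. For each $q\ge0$, there are finitely many subgroups
$G'_1,\dots,G'_m$ of $G$ such that
\[
\Sigma^q(X,\k)=H^1(X,\R)\setminus\bigcup_{k=1}^m L_k,
\qquad\text{where } L_k=H^1(G/G'_k,\R).
\]
They can be taken from a finite set which depends only on $X$.
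\end{theorem}

\begin{proof}
We first recall why $\Sigma^q(X,\k)$ is open. Let $C$ be the chain complex of
the universal cover of a finite model of $X$. If $\xi\in\Sigma^q(X,\k)$, then
$\widehat{\k\pi}_\xi\otimes C$ has a chain contraction in degrees at most $q$.
Truncating its entries gives maps $\delta$ over $\k\pi$ such that
$\partial\delta+\delta\partial=1-A$ in those degrees, where the entries of $A$
are supported in $\set{\xi>0}$. The last condition also holds for all $\xi'$
near $\xi$. It makes $1-A$ invertible over $\widehat{\k\pi}_{\xi'}$, so that
every cycle of degree at most $q$ is a boundary.

Thus the complement $Z$ of $\Sigma^q(X,\k)$ is closed. It contains
$0=H^1(G/G,\R)$. Let $\G$ be given by Theorem~\ref{thm:strata}, for the map $a$
and a Whitney stratification of $X$. For a nonzero $\xi\in Z$, let $G'$ be the
subgroup generated by the members of $\G_\xi$, so that
\[
L=H^1(G/G',\R)=\bigcap_{G''\in\G_\xi}H^1(G/G'',\R).
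\]
The nonzero classes $\xi'$ with $\G_{\xi'}=\G_\xi$ form the complement in $L$ of
finitely many proper subspaces. They all lie in $Z$, by
Theorem~\ref{thm:strata}(2) and \eqref{eq:dualizing}. Since $Z$ is closed, we
have $\xi\in L\subseteq Z$. There are only finitely many possibilities for $G'$.
\end{proof}

Let $\nu\colon\pi\to\Z^r$ be an epimorphism. Say that $\nu$ is of \emph{finite
$q$-type} if the chain complex of the universal cover of $X$ is homotopy
equivalent, over $\Z[\ker\nu]$, to a complex of projective modules which are
finitely generated in degrees at most $q$. For aspherical $X$, this means that
$\ker\nu$ is of type $\mathrm{FP}_q$. By \cite{BR88,FGS10}, the epimorphism
$\nu$ is of finite $q$-type if and only if all nonzero classes in
$\nu^*H^1(\Z^r,\R)$ belong to $\Sigma^q(X,\Z)$.

\begin{corollary}
\label{cor:finiteness}
Let $L_1,\dots,L_m$ be the subspaces given by Theorem~\ref{thm:sigma} for
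$\k=\Z$.
\begin{enumerate}
\item The set $\Sigma^q(X,\Z)$ is invariant under $\xi\mapsto-\xi$, and it is
empty or dense.
\item An epimorphism $\nu\colon\pi\to\Z^r$ is of finite $q$-type if and only if
$\nu^*H^1(\Z^r,\R)$ meets each $L_k$ only in $0$. This is a Zariski open
condition on the Grassmannian of $r$-planes.
\item If $X$ is a compact K\"ahler manifold and some epimorphism $\pi\to\Z$ is
of finite $q$-type, then so is some epimorphism $\pi\to\Z^2$.
\end{enumerate}
\end{corollary}

\begin{proof}
Only (3) needs comment. There the $L_k$ are proper subspaces of even
codimension, so a general rational $2$-plane meets each of them only in $0$.
\end{proof}

\subsection{The subspaces which occur}
For smooth $X$, the morphisms which appear in Theorem~\ref{thm:sigma} must have
large fibers.

\begin{theorem}
\label{thm:fibers}
Suppose $X$ is smooth of dimension $n$, and the subspace $L=H^1(G/G',\R)$ is
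disjoint from $\Sigma^q(X,\k)$. Then $X\times_{G/G'}X$ has codimension at most
$q$ in $X\times X$. If the Albanese map has finite fibers, then
$\codim L\ge n-q$, and $\codim L\ge2(n-q)$ when $G$ is compact.
\end{theorem}

\begin{proof}
Let $f\colon X\to G/G'$ be the composite, and let $c$ be the codimension of the
fiber product. If $G'=G$, then $c=0$. Otherwise, we use the universal covers and
$\F=\omega_X=\k[2n]$. Over a stratum $S$ where $f$ has fibers of dimension $e$,
the stalks of $\K$ lie in degrees at most $2e-2n$. Since
$2e+\dim S\le 2n-c$, fact (S2) gives $\pH^{-i}\K=0$ for $i<c$. By
Theorem~\ref{thm:generic}, a generic $\xi\in L$ has
$H_i(X,\widehat{\k\pi}_\xi)=0$ for $i<c$. Hence $c\le q$.

If $a$ has finite fibers, the fibers of $f$ have dimension at most $\dim G'$, so
$c\ge n-\dim G'$. Finally, $\codim L=\rank\pi_1(G')$ is at least $\dim G'$, and
it equals $2\dim G'$ when $G$ is compact.
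\end{proof}

\begin{remark}
The number $c$ is the minimum of $\dim S+2\codim f^{-1}(S)$ over the strata $S$
which meet $f(X)$. For $q=1$ and $L\neq 0$, the image of $f$ is therefore a
curve, as in \cite{De10,Ro24}. For $q=2$, either the image has dimension at most
$2$, or $f$ contracts a divisor to a point.
\end{remark}

\section{Characteristic varieties}
\label{sect:cv}

\subsection{Characters with a pole}
Let $k$ be an algebraically closed field, and let $\Char(G)$ be the algebraic
torus $\Hom(\Lambda,k^*)$. Each subgroup $G'$ gives a subtorus $\Char(G/G')$.
Let $f\colon X\to G$ be any morphism, in either setting of \S\ref{subsec:conv},
and let $\F$ be a constructible complex of $k$-vector spaces on $X$. Fix $j$ and
$r$, and put
\begin{equation}
\label{eq:W}
W=\set{\chi\in\Char(G):\dim H^j_c(X,\F\otimes f^*\chi)\ge r}.
\end{equation}
These groups are computed by specializing a finite complex of free
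$k[\Lambda]$-modules. So $W$ is Zariski closed, and the same formula describes
its points over any extension of $k$.

Let $\G$ be as in Theorem~\ref{thm:strata}, and put $\OO=k[[s]]$ and $K=k((s))$.

\begin{proposition}
\label{prop:pole}
Let $\chi\colon\Lambda\to K^*$ be a $K$-point of $W$ whose valuation
$\xi\colon\Lambda\to\Z$ is nonzero, and let $G'$ be maximal in $\G_\xi$. Then
$\chi\chi'$ lies in $W$, for every $K$-point $\chi'$ of $\Char(G/G')$.
\end{proposition}

\begin{proof}
Let $g\colon X\to G/G'$ be the composite, so that $\xi$ is generic for $g$.
We use the cover of $g$ obtained by pulling back the infinite cyclic covering of
$G/G'$ defined by $\xi$. Let $t$ be the generator of its deck group with
$m=\xi(t)>0$.

Write $\chi=\chi_0\,s^{\xi}$, where $\chi_0$ takes values in $\OO^*$. Apply
\S\ref{sect:novikov} with $\k=\OO$ to the complex $\F\otimes_kf^*\chi_0$. The
cochain complex $C$ from the proof of Lemma~\ref{lem:milnor} is a finite complex
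of free $\OO[t^{\pm1}]$-modules. The Novikov ring is $A=\OO[[t]][t^{-1}]$.
We have $A/(t-s^m)=K$, and the corresponding specialization of $C$ computes
$H^*_c(X,\F\otimes f^*\chi)$. By Theorem~\ref{thm:generic},
\[
H^i(A\otimes C)=\varprojlim M^0_b(P^i),\qquad P^i=\pH^i\K .
\]

We claim that $t-s^m$ acts injectively on this module, for each $i$. The sheaf
$P^i$ is pulled back from a constructible one on $G/G'$. So its Morse groups
form a finite list of finitely generated $\OO$-modules. Choose $e$ so that $s^e$
kills all of their torsion. By (S3), for each $l\ge e$ the perverse sheaf
$\ker(s^l|P^i)/\ker(s^e|P^i)$ is negligible. By Theorem~\ref{thm:half}, it
follows that $s^e$ kills the $\OO$-torsion of $M^0_b(P^i)$, for every regular $b$.

Now let $y=(y_b)$ be an element of the limit with $ty=s^my$. A class with
compact support restricts to zero on a sufficiently distant half-space, so
$y_b=0$ for $b\ll0$. For fixed $b$ and large $l$, we get
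\[
s^{lm}y_b=(t^ly)_b=t^l(y_{b-lm})=0 .
\]
Hence $s^ey=0$. Then $t^ey=s^{em}y=0$, and so $y=0$, which proves the claim.

The localization of $A$ at $(t-s^m)$ is a discrete valuation ring. By the claim,
all the modules $H^i(A\otimes C)$ become free over it. Since $A$ is a subring of
the field $K((t))$, we obtain
\begin{equation}
\label{eq:rank}
r\le\dim_KH^j_c(X,\F\otimes f^*\chi)=\rank_AH^j(A\otimes C)=d(\chi_0),
\end{equation}
where, for a $K$-point $\eta$ of $\Char(G)$, we set
\[
d(\eta)=\dim_{K((t))}H^j_c\big(X,\F\otimes f^*\eta\otimes K((t))\big).
\]

Let $Q_\eta=\pH^jRg_!(\F\otimes f^*\eta)$. Apply Theorem~\ref{thm:generic} with
$\k=K$, once to $g$ and once to the identity of $G/G'$. It shows that
$H^*_c(G/G',Q_\eta\otimes K((t)))$ is concentrated in degree $0$ and has
dimension $d(\eta)$. So $d(\eta)$ is the Euler characteristic of $Q_\eta$.
Multiplying $\eta$ by a point of $\Char(G/G')$ tensors $Q_\eta$ with a local
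system of rank $1$, which does not change the Euler characteristic. Therefore
$d$ is constant on the coset $\chi_0\Char(G/G')=\chi\Char(G/G')$.

Finally, $d(\eta)$ is the generic dimension in a family over $K[t^{\pm1}]$ whose
member at $t=1$ is $H^j_c(X,\F\otimes f^*\eta)$. By semicontinuity and
\eqref{eq:rank}, the whole coset lies in $W$.
\end{proof}

\subsection{Linearity}
We can now describe the components of \eqref{eq:W}.

\begin{theorem}
\label{thm:linear}
Over an algebraically closed field $k$ of any characteristic, each irreducible
component of $W$ is a translate of $\Char(G/G')$, for some subgroup $G'$ of $G$.
\end{theorem}

\begin{proof}
Let $W_1$ be a component. Let $\G_1$ be the set of those $G'\in\G$ for which
$W_1$ is invariant under $\Char(G/G')$, and let $T$ be the product of these
subtori. Then $T=\Char(G/G_0)$, where $G_0$ is the identity component of the
intersection of the members of $\G_1$.

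For $G'\in\G\setminus\G_1$, the points $w$ with $w\Char(G/G')\subseteq W_1$ form
a proper closed subset of $W_1$. Choose $w\in W_1$ outside these finitely many
subsets, and outside the other components of $W$. We claim that $W_1=wT$.

If not, there is an irreducible curve in $W_1$ which passes through $w$ and is
not contained in $wT$. Regard the elements of $\Lambda$ as functions on
$\Char(G)$. Some $\lambda\in\Lambda$ is trivial on $T$ and nonconstant on the
curve. It has a zero at some point of the smooth projective model of the curve.
Completing the function field at that point gives a $K$-point $\chi$ of $W$,
lying over the generic point of the curve, whose valuation satisfies
$\xi(\lambda)\ne0$.

Let $G'$ be maximal in $\G_\xi$. By Proposition~\ref{prop:pole}, every translate
of the curve by a point of $\Char(G/G')$ lies in $W$. In particular,
$w\Char(G/G')$ lies in $W$, and hence in $W_1$. By the choice of $w$, we have
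$G'\in\G_1$. So $\lambda$ is trivial on $\Char(G/G')$, that is,
$\lambda\in\pi_1(G')$. But $\xi$ vanishes on $\pi_1(G')$, a contradiction.
\end{proof}

\begin{theorem}
\label{thm:cv}
Let $X$ be a connected normal complex algebraic variety or a connected compact
K\"ahler manifold, and let $\LL$ be a local system of finite-dimensional
$k$-vector spaces on $X$. For all $i$ and $r$,\[
\set{\chi\in\Hom(\pi,k^*):\dim H^i(X,\LL\otimes k_\chi)\ge r}
\]
is a finite union of translates of subtori $a^*\Char(G/G')$. If $k$ has positive
characteristic, then each component of $\V^i_r(X,k)$ is a translate by a
character of finite order.
\end{theorem}

\begin{proof}
By Lemma~\ref{lem:alb}, the group $\Hom(\pi,k^*)$ is a finite union of cosets
$\eta\cdot a^*\Char(G)$. The space $H^i(X,\LL\otimes k_\chi)$ is dual to
$H_i(X,\LL^\vee\otimes k_{\chi^{-1}})$. In view of \eqref{eq:dualizing}, the
first claim follows from Theorem~\ref{thm:linear}, applied to the complexes
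$\F=\omega_X\otimes\LL^\vee\otimes k_{\eta^{-1}}$.

In characteristic $p$, the variety $\V^i_r(X,k)$ is defined over $\FF_p$. So
each of its components has a point over $\overline\FF_p$, and every such point
has finite order.
\end{proof}

\subsection{Some consequences}
First, the codimension estimate of \cite{Sch15,BSS18} holds in all
characteristics.

\begin{corollary}
\label{cor:codim}
Let $P$ be a constructible perverse sheaf of $k$-vector spaces on a compact
complex torus $G$. Then $\set{\chi:H^j(G,P\otimes\chi)\ne0}$ has codimension at
least $2|j|$ in $\Char(G)$.
\end{corollary}

\begin{proof}
By Theorem~\ref{thm:linear}, a component has the form $\chi\Char(G/G')$, and so
has codimension $2\dim G'$. Let $g\colon G\to G/G'$ be the projection. We claim
that $\pH^jRg_*(P\otimes\chi)\neq0$. This is clear if $G'=G$. Otherwise, choose
an integral class which is generic for $g$. The associated Novikov ring is
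$k((t))$, and it defines a point of $\Char(G/G')$ over that field. Hence
$H^j(G,P\otimes\chi\otimes k((t)))\ne0$, and the claim follows from
Theorem~\ref{thm:generic}. Since $Rg_*$ has perverse amplitude
$[-\dim G',\dim G']$, we get $|j|\le\dim G'$.
\end{proof}

Next, let $X_m$ be the abelian cover of $X$ with group $H_1(X,\Z/m)$. Sarnak and
Adams \cite{SA94} showed that the rational Betti numbers of such covers depend
quasi-polynomially on $m$.

\begin{corollary}
\label{cor:periodic}
Let $X$ be as in Theorem~\ref{thm:cv}, and let $p$ be a prime. For $m$ prime to
$p$, the function $m\mapsto\dim H^i(X_m,\FF_p)$ is given by a quasi-polynomial.
\end{corollary}

\begin{proof}
Let $k=\overline\FF_p$. The dimension in question is the sum, over $r\ge1$, of
the number of $\chi\in\V^i_r(X,k)$ with $\chi^m=1$. By Theorem~\ref{thm:cv} and
inclusion--exclusion, it is enough to count such points on a torsion translate
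$\eta T$ of a subtorus. There are $m^{\dim T}$ of them if $\eta^m\in T$, and
none otherwise.
\end{proof}

\begin{example}
No normal variety or compact K\"ahler manifold has $\pi_1=\Z^2$ and
\[
\pi_2\cong\FF_p[t_1^{\pm1},t_2^{\pm1}]/(1+t_1+t_2)
\]
as a module over $\pi_1$. Indeed, for $\chi\ne1$ we would have
$H_2(X,k_\chi)=\pi_2\otimes_{\Z\pi_1}k_\chi$. In characteristic $p$, the line
$1+t_1+t_2=0$ would then be a component of the homology jump locus, although it
is not a translated subtorus. This module is invisible to local systems in
characteristic zero.
\end{example}

\section{Linear and elliptic arrangements}
\label{sect:arr}

\subsection{Hyperplane arrangements}
Let $\A$ be a central, essential arrangement in $\C^{n+1}$, with projective
complement $U\subseteq\PP^n$. The group $H_1(U,\Z)$ is generated by the
meridians $a_H$. For a flat $Y$, let $a_Y=\sum_{H\supseteq Y}a_H$. We call $Y$
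\emph{connected} if $0\ne Y\ne\C^{n+1}$ and the hyperplanes containing $Y$ form
an irreducible arrangement. The last assertion below is a bound of the kind
announced in \cite{DSY16}, and it is proved by the method of that paper.

\begin{theorem}
\label{thm:hyp}
For each $q$, the complement of $\Sigma^q(U,\k)$ in $H^1(U,\R)$ is a finite
union of rational linear subspaces, each of codimension at least $n-q$. If
$q<n$, each of these subspaces lies in a hyperplane $\set{\xi(a_Y)=0}$, for some
connected flat $Y$.
\end{theorem}

\begin{proof}
The Albanese map embeds $U$ in $(\C^*)^{|\A|-1}$. So the first assertion follows
from Theorems~\ref{thm:sigma} and \ref{thm:fibers}.

Let $\iota$ be the inclusion of $U$ in its minimal wonderful compactification
\cite{DCP95}. The boundary has normal crossings. Its components correspond to
the connected flats, and their meridians $\gamma_Y$ have homology classes $a_Y$.
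Suppose that $\xi(a_Y)\ne0$ for all connected $Y$, and put
$M=\widehat{\k\pi}_\xi$. Then each $1-\gamma_Y$ is a unit in $M$. The local
fundamental group at a boundary point is abelian and contains such a meridian,
so it has no cohomology with coefficients in $M$. Thus $\iota_!M=R\iota_*M$, and
\[
H_i(U,M)=H^{2n-i}_c(U,M)=H^{2n-i}(U,M).
\]
This vanishes for $i<n$, because $U$ is Stein. So for $q<n$, each of our
subspaces lies in the union of the hyperplanes $\set{\xi(a_Y)=0}$, and hence in
one of them.
\end{proof}

\subsection{Elliptic arrangements}
Let $E$ be an elliptic curve, and let $U\subseteq E^n$ be the complement of
finitely many fibers of nonzero homomorphisms $E^n\to E$.

\begin{corollary}
\label{cor:elliptic}
For each $q$, the complement of $\Sigma^q(U,\k)$ is a finite union of rational
linear subspaces, each of codimension at least $n-q$. For every prime $p$, all
the varieties $\V^i_r(U,\overline\FF_p)$ are finite unions of torsion translates
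of subtori.
\end{corollary}

\begin{proof}
The inclusion $U\to E^n$ factors through the Albanese map, which is therefore
injective. Apply Theorems~\ref{thm:sigma}, \ref{thm:fibers} and \ref{thm:cv}.
\end{proof}

\subsection{Configuration spaces}
The space of $n$ distinct ordered points on a smooth algebraic curve other than
$\PP^1$ is a smooth, aspherical variety. Its $\Sigma$-invariants are therefore
those of its fundamental group. For the classical pure braid groups, $\Sigma^1$
was computed in \cite{KMM15}, and parts of the higher invariants in
\cite{Za17}. Theorem~\ref{thm:sigma} and Corollary~\ref{cor:finiteness} give
the following.

\begin{corollary}
Let $\Gamma$ be the $n$-string pure braid group of a smooth complex algebraic
curve other than $\PP^1$. For each $q$, there are finitely many rational
subspaces $L_k\subseteq H^1(\Gamma,\R)$ whose union is the complement of
$\Sigma^q(\Gamma,\Z)$. The kernel of an epimorphism $\nu\colon\Gamma\to\Z^r$ is
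of type $\mathrm{FP}_q$ if and only if $\nu^*H^1(\Z^r,\R)\cap L_k=0$ for all $k$.
\end{corollary}

\end{document}
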